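\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Conf}{\mathrm{Conf}}
\begin{document}

\title{Homomorphisms between pure braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the homomorphisms $P_n\to P_m$ between pure braid groups,
for all $n$ and $m$. Each of them is assembled by cabling and twisting
from pieces of three kinds: homomorphisms with cyclic image,
homomorphisms that factor through a free group of rank two, and
forgetful maps followed by homeomorphisms. In particular we describe
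all embeddings $P_n\to P_m$ and all sections of the forgetful maps
$P_m\to P_n$, for $n\geq4$. We also classify the irreducible
homomorphisms from a pure braid group of a closed surface of genus
different from one to a pure braid group, modulo its centre, of any
closed surface.
\end{abstract}
\maketitle

\section{Introduction}
The pure braid group $P_n$ is the fundamental group of the space
\[
\Conf_n(\C)=\{z\in\C^n\,|\,z_i\neq z_j \text{ for } i\neq j\}.
\]
Its quotient by the centre is the fundamental group of the moduli
space $M_{0,n+1}$ of $n+1$ labelled points on the sphere. Both spaces
are aspherical, so that homomorphisms $P_n\to P_m$ up to conjugation
are the same as homotopy classes of continuous rules producing $m$
distinct labelled points from $n$ given ones.

The subject of this paper is the problem of listing these
homomorphisms. For the full braid groups the corresponding problem has
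a long history: homomorphisms $B_n\to B_m$ were classified, for $n$
not too small, by Lin \cite{Lin} for $m<n$, by Castel \cite{Castel}
for $m\leq n+1$ and by Chen, Kordek and Margalit \cite{CKM} for
$m\leq 2n$. These results depend on the braid relation, which makes
all generators conjugate. The pure braid group has no such relation.
It maps onto a free group of rank two, and therefore has a great many
homomorphisms to any given group.

We solve the problem for pure braid groups, with no restriction
relating $m$ to $n$ and no assumption on the kernel or the image. The
main step is Theorem \ref{t-main}. It says that, modulo centres, a
homomorphism whose image preserves no system of curves has cyclic
image, or factors through one of the forgetful maps to the free group
$\pi_1(M_{0,4})$, or is a forgetful map followed by a homeomorphism.
The same theorem covers the pure braid groups of closed surfaces, with
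the exception of the torus as a source. For the plane it leads to a
normal form for all homomorphisms (Theorem \ref{t-normal}), and to a
description of the embeddings, of the homomorphisms with image of
finite index and of the sections of forgetful maps (Corollaries
\ref{c-inj}--\ref{c-sec}).

Several special classes of homomorphisms were known. Bell and Margalit
\cite{BM} determined the injections $P_n\to P_n$, and Kida and Yamagata
\cite{KY} did the same for closed surfaces of genus at least two. We
use both results. Cohen, Falk and Randell \cite{CFR} determined the
epimorphisms from $P_n$ to non-abelian free groups. In genus at least
two, Chen \cite{Chen1} determined the epimorphisms between pure braid
groups of a fixed surface and their homomorphisms to torsion-free
hyperbolic groups. She also classified the sections of
$P_{n+1}\to P_n$ \cite{Chen2}. Holomorphic maps between configuration
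spaces were studied by Lin \cite{Lin} and by Chen and Salter \cite{CS}.

The proof is an induction in which one point of the target is
forgotten. If the homomorphism becomes reducible, the source acts on
one of the trees studied by Kent, Leininger and Schleimer \cite{KLS}.
If it becomes cyclic, the source acts on hyperbolic three-space. Both
kinds of action are ruled out by an elementary argument with commuting
elements (Proposition \ref{p-rank}). For hyperbolic space this
statement is close to the results of \cite{CFR,Chen1} just mentioned.
For trees it is in the spirit of the factorisation theorem of Gromov
and Schoen \cite{GS}, but no harmonic maps are needed. The facts on
mapping class groups that we use are collected in the Appendix.

\section{Classification of irreducible homomorphisms}
Let $\Sigma$ be a closed connected oriented surface, and put
\[
s(\Sigma)=4,\ 2,\ 1\qquad\text{if the genus of $\Sigma$ is $0$, $1$,
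at least $2$, respectively.}
\]
For a finite set $N\subset\Sigma$ with $|N|\geq s(\Sigma)$, let
$\Gamma_N=\Gamma_N(\Sigma)$ be the group of those mapping classes of
$(\Sigma,N)$ that fix each point of $N$ and become trivial when $N$ is
forgotten. In genus at least two this is the pure braid group
$\pi_1\Conf_{|N|}(\Sigma)$. In genus zero and one it is the quotient
of the pure braid group by its centre.

For $Q\subset N$ with $|Q|\geq s(\Sigma)$ there is a surjective
forgetful map $p_Q\colon\Gamma_N\to\Gamma_Q$. If $|N|>s(\Sigma)$, the
kernel of $p_{N\sm x}$ is the point-pushing subgroup
\[
F_x\simeq\pi_1(\Sigma\sm(N\sm x),x),
\]
a free group, on which $\Gamma_N$ acts by conjugation as it acts on
the fundamental group \cite[Ch.~4]{FM}. The kernel of $p_Q$ is
generated by the $F_x$ with $x\notin Q$. For $x\in Q$, the map $p_Q$
sends $F_x$ onto the point-pushing subgroup of $x$ in $\Gamma_Q$. If
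$|N|=s(\Sigma)$, then $\Gamma_N$ is free of rank two in genus zero and
one, and is $\pi_1(\Sigma)$ otherwise. In particular all the groups
$\Gamma_N$ are torsion-free.

A \emph{curve} is an isotopy class of simple closed curves in
$\Sigma\sm N$ that bound no disc with fewer than two marked points. A
\emph{multicurve} is a set of disjoint curves.

\begin{defn}
A subgroup of $\Gamma_N$ is \emph{reducible} if it preserves a
non-empty multicurve. It is \emph{large} if it is neither reducible
nor cyclic.
\end{defn}

\begin{exa}
Let $Q\subset N$ and let $h\colon(\Sigma,Q)\to(\Sigma',M)$ be a
homeomorphism, possibly reversing the orientation. The homomorphism
$h_*\circ p_Q\colon\Gamma_N(\Sigma)\to\Gamma_M(\Sigma')$ is called
\emph{geometric}.
\end{exa}

\begin{exa}
Let $\Sigma$ be the sphere and $|Q|=4$. Any two elements of
$\Gamma_M(\Sigma')$ define a homomorphism from the free group
$\Gamma_Q$, and hence one from $\Gamma_N$. Its image is large if the
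two elements are independent pseudo-Anosov classes.
\end{exa}

\begin{thm}\label{t-main}
Let $\Sigma,\Sigma'$ be closed oriented surfaces, where $\Sigma$ is
not a torus, and let
$\varphi\colon\Gamma_N(\Sigma)\to\Gamma_M(\Sigma')$ be a homomorphism.
Then at least one of the following holds.
\begin{enumerate}
\item[(a)] The image of $\varphi$ is reducible.
\item[(b)] The image of $\varphi$ is cyclic.
\item[(c)] $\varphi$ factors through $p_Q$ for some $Q\subset N$ with
$|Q|=s(\Sigma)$.
\item[(d)] $\varphi$ is geometric.
\end{enumerate}
\end{thm}

\begin{rem}
In genus zero this says that a continuous map $M_{0,n}\to M_{0,m}$
with irreducible monodromy factors up to homotopy through a circle or
through a cross-ratio, unless it is homotopic to a forgetful map
composed with a permutation of the points and possibly with complex
conjugation.
\end{rem}

The proof occupies the remainder of this section. We first recall
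three relations. We write $T_e$ for the Dehn twist about $e$. If
$\sigma$ is an arc joining two marked points, $T_\sigma$ is the twist
about the boundary of a neighbourhood of $\sigma$. Arcs and loops
avoid the marked points other than their end points. For a loop $a$
based at $x\in N$ we denote by $a_x\in F_x$ the push of $x$ along $a$.
It commutes with every mapping class supported away from $a$.
\begin{enumerate}
\item[(R1)] If $a$ is simple, then $a_x=T_\alpha T_\beta^{-1}$, where
$\alpha,\beta$ are the boundary circles of an annular neighbourhood of
$a$.
\item[(R2)] If a curve $e$ bounds a disc $D$ in $\Sigma$, then $T_e$ is
a product of twists $T_\sigma$ with $\sigma\subset D$. All of them
commute with $T_e$.
\item[(R3)] Let $u,v$ be simple loops based at $x\neq y$ that cross
exactly once. Let $\sigma$ be any of the four arcs that follow $u$
from $x$ to the crossing and then $v$ to $y$. Then, for suitable
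orientations of $u$ and $v$, we have
$v_yu_xv_y^{-1}=T_\sigma^{\pm1}u_x$.
\end{enumerate}
For (R1) and (R2) see \cite[Ch.~4 and 9]{FM}. Relation (R3) says that
pushing $y$ along $v$ drags a finger out of $u$, which follows $v$ from
the crossing and encircles $y$.

Next we fix a common language for two kinds of groups $G$.
\begin{enumerate}
\item[(K)] $G$ is isomorphic to a torsion-free discrete subgroup of
$\mathit{PSL}_2(\C)$. An element $h$ is \emph{active} if $h\neq1$, and
then $E(h)$ is its centraliser.
\item[(T)] $G$ is equipped with an action on a simplicial tree. An
element $h$ is \emph{active} if it has no fixed point, and then $E(h)$
is the stabiliser of its axis.
\end{enumerate}
In both cases an active element $h$, with centraliser $C(h)$, has the
following properties.
\begin{enumerate}
\item[(E1)] $C(h)\subset E(h)$.
\item[(E2)] If $h'\in E(h)$ is active, then $E(h')=E(h)$.
\item[(E3)] If $ghg^{-1}\in E(h)$, then $g\in E(h)$.
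\item[(E4)] There is a homomorphism $\chi$ from $C(h)$ to a
torsion-free abelian group such that $u\in C(h)$ is active if and only
if $\chi(u)\neq0$. In particular, if $h$ is a product of elements of
$C(h)$, then one of them is active.
\end{enumerate}
Indeed, in case (K) the group $E(h)$ is the stabiliser of the set of
fixed points of $h$ on the sphere at infinity. It is abelian and
self-normalising, and $\chi$ is the identity. In case (T) the axis is
the only line preserved by an active element, the group $C(h)$ acts on
it by translations, and $\chi$ is the signed translation length.

\begin{lem}\label{l-discs}
Let $\Sigma$ be the sphere, let $\sigma,\tau$ be disjoint arcs, and let
$y\in N$ be different from their four end points. Then $F_y$ is
generated by elements commuting with $T_\sigma$ and elements commuting
with $T_\tau$.
\end{lem}

\begin{proof}
The surface $\Sigma\sm(N\sm y)$ is the union of the complements of
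$\sigma$ and of $\tau$. These two open sets have a connected
intersection containing $y$. By van Kampen's theorem, $F_y$ is
generated by pushes along loops that miss $\sigma$ or miss $\tau$.
\end{proof}

\begin{lem}\label{l-handle}
Let $\Sigma$ have genus at least two, let $x\neq y\in N$, and let
$\rho$ be a homomorphism from the subgroup $F_xF_y$ to a group of type
\textup{(K)} or \textup{(T)}. Suppose that $h=\rho(a_x)$ is active for
some non-separating simple loop $a$ based at $x$. Then
$\rho(F_y)\subset E(h)$.
\end{lem}

\begin{proof}
Put $E=E(h)$. By (E1), pushes of $y$ along loops disjoint from $a$ are
mapped to $E$. Call an arc from $x$ to $y$ admissible if it meets $a$
only at $x$. We claim that $\rho(T_\sigma)\in E$ for some admissible
arc $\sigma$.

Take any admissible arc $\sigma_0$. Choose a simple loop $a'$ based at
$y$ such that $a$ and $a'$ bound an annulus that contains $\sigma_0$
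and has no marked point in its interior. Orient $a'$ parallel to $a$.
By (R1) we have $a_x=T_\alpha T_\beta^{-1}$ and
$a'_y=T_\beta T_\gamma^{-1}$, up to inverting both. Here $\beta$ is the
core of the annulus and $\alpha,\gamma$ lie just outside it. Thus
$a_x$ and $a'_y$ commute, and $\delta=a_xa'_y$ commutes with
$T_{\sigma_0}$. By (E4) one of $\rho(\delta)$, $\rho(a'_y)$ is active,
and by (E2) the subgroup attached to it is $E$.

If $\rho(\delta)$ is active, then $\rho(T_{\sigma_0})\in E$. If
$\rho(a'_y)$ is active, then pushes of $x$ along loops disjoint from
$a'$ are mapped to $E$. The complement of the open annulus is
connected and has positive genus. Hence it contains simple loops $u$
at $x$ and $v$ at $y$ that cross once and meet its boundary only at
their base points. Then $\rho(u_x),\rho(v_y)\in E$, and (R3) gives an
admissible arc $\sigma$ with $\rho(T_\sigma)\in E$. This proves the
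claim.

The complement of $a\cup\sigma$ is connected. So there is a simple
loop $b$ at $y$ that runs parallel to $\sigma$, crosses $a$ next to
$x$, and returns to $y$ without meeting $a$ again. By (R3), for
suitable orientations,
\[
\rho(b_y)\,\rho(a_x)\,\rho(b_y)^{-1}=\rho(T_\sigma)^{\pm1}\rho(a_x)\in E.
\]
Therefore $\rho(b_y)\in E$ by (E3). Finally, $a\sm x$ is a
non-separating proper arc in $\Sigma\sm(N\sm y)$ which $b$ crosses
once. Hence $F_y$ is generated by $b_y$ and by the pushes along loops
disjoint from $a$.
\end{proof}

\begin{prop}\label{p-rank}
Suppose that $\Sigma$ is not a torus and that $|N|>s(\Sigma)$. Let
$\rho\colon\Gamma_N\to G$ be a homomorphism. In case \textup{(K)} one of
the groups $\rho(F_y)$, $y\in N$, is abelian. In case \textup{(T)} one
of them fixes a point of the tree or preserves a line.
\end{prop}

\begin{proof}
Fix $x\in N$ and a standard system of generators of $F_x$. It consists
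of simple loops meeting only at $x$: two for each handle and one around
each point of $N\sm x$. For any two of them $u,v$, one of
$uv$, $uv^{-1}$ is homotopic to a simple loop. This loop bounds a disc
in $\Sigma$ if $u$ and $v$ both encircle marked points, and is
non-separating otherwise.

Suppose that none of these finitely many simple loops has an active
push. In case (K) the group $\rho(F_x)$ is then trivial. In case (T)
the fixed sets of the generators meet pairwise, so $\rho(F_x)$ has a
fixed point \cite[I.6.5]{Serre}. We may therefore assume that
$\rho(a_x)$ is active for a simple loop $a$ that bounds a disc or is
non-separating. It suffices to show that $\rho(F_y)\subset E(h)$ for
some $y$ and some active $h$.

If $a$ is non-separating, this is Lemma \ref{l-handle}. So let $a$
bound a disc. By (R1), (R2) and (E4) there is an arc $\sigma$ for which
$h=\rho(T_\sigma)$ is active.

Let $\Sigma$ be the sphere. Apply (R2) and (E4) to the disc
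complementary to a neighbourhood of $\sigma$. We obtain an arc $\tau$
disjoint from $\sigma$ with $\rho(T_\tau)$ active, and
$E(\rho(T_\tau))=E(h)$ by (E1) and (E2). Since $|N|\geq5$, there is a
point $y\in N$ on neither arc. By Lemma \ref{l-discs} and (E1) we get
$\rho(F_y)\subset E(h)$.

In genus at least two we show that $\rho(T_\sigma)$ cannot be active.
Put $k=|N|-1$ and let $Y\to\Conf_k(\Sigma)$ be the bundle of unit
tangent vectors at the first point. Doubling this point in the
direction of the vector gives a homomorphism $\pi_1(Y)\to\Gamma_N$,
which for a suitable base point sends the central class of the fibre
to $T_\sigma^{\pm1}$. The kernel of
$H^2(\Sigma^k,\Q)\to H^2(\Conf_k(\Sigma),\Q)$ is spanned by the classes
of the diagonals, and their K\"unneth components of type
$H^1\otimes H^1$ are linearly independent. The Euler class of $Y$ is a
non-zero multiple of the class of a point of the first factor, so it
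does not lie in this kernel. Hence the fibre has finite order in
$H_1(Y,\Z)$. This gives $\chi(h)=0$ in (E4), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
We use induction on $|M|$. Assume that (a), (b), (c) fail. Then
$\varphi$ factors through the map that forgets all $y$ with
$\varphi(F_y)=1$, and more than $s(\Sigma)$ points remain. We may
replace $N$ by the set of remaining points. By Lemma \ref{l-large},
\begin{equation}\label{e-large}
|N|>s(\Sigma),\qquad \varphi(F_y)\text{ is large for every $y\in N$.}
\end{equation}
Large groups are not abelian. If $|M|=s(\Sigma')$, then $\Gamma_M$ is
of type (K), and \eqref{e-large} contradicts Proposition \ref{p-rank}.
So $|M|>s(\Sigma')$. For $z\in M$ put
\[
\varphi_z=p_{M\sm z}\circ\varphi,\qquad S_z=\Sigma'\sm(M\sm z).
\]
The kernel of $p_{M\sm z}$ is the free group $F_z\simeq\pi_1(S_z)$.

\smallskip
\emph{Step 1. The image of $\varphi_z$ is large for every $z\in M$.}
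Suppose that it is reducible, which includes the case that it is
trivial. By Lemma \ref{l-tree}, the image of $\varphi$ acts on a tree
in such a way that no large subgroup fixes a point or preserves a
line. Suppose instead that it is irreducible and cyclic. Then it is
generated by a pseudo-Anosov class, and the image of $\varphi$ lies in
the fundamental group of the mapping torus of this class. That group
is of type (K) by Thurston's hyperbolisation theorem \cite{Otal}. In
both cases Proposition \ref{p-rank} contradicts \eqref{e-large}.

By induction, $\varphi_z$ factors through $p_{Q_z}$ for some
$Q_z\subset N$ such that
\begin{equation}\label{e-ind}
|Q_z|=s(\Sigma),\qquad\text{or}\qquad \varphi_z=(h_z)_*\circ p_{Q_z}
\text{ is geometric.}
\end{equation}
For $y\notin Q_z$ we have $\varphi(F_y)\subset F_z$.

\smallskip
\emph{Step 2. The set $N\sm Q_z$ has at most one element.}
Suppose that it contains $x\neq y$. In genus at least two $F_x$ is
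generated by pushes along non-separating simple loops, so one of them
has non-trivial image. Lemma \ref{l-handle}, applied to
$\varphi\colon F_xF_y\to F_z$, shows that $\varphi(F_y)$ is abelian.
This contradicts \eqref{e-large}.

Let $\Sigma$ be the sphere. Twists $T_\sigma$ about arcs with the same
end points are conjugate in $\Gamma_N$. The group $F_x$ is generated by
such twists, one for each pair $\{x,i\}$, and their product in a
suitable order is trivial. As $\varphi(F_x)$ is not cyclic, at least
three of these twists have non-trivial image. The same holds for $y$.
Hence there are disjoint arcs $\sigma$ from $x$ and $\tau$ from $y$
with $\varphi(T_\sigma)\neq1$ and $\varphi(T_\tau)\neq1$. These two
elements of the free group $F_z$ commute, so they have a common power
$u\neq1$. Take $w\in N$ on neither arc. By Lemma \ref{l-discs} the
large group $\varphi(F_w)$ commutes with $u$, contrary to Lemma
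\ref{l-large}.

\smallskip
\emph{Step 3. There is a point $z$ with $Q_z\neq N$.}
Otherwise \eqref{e-large} and \eqref{e-ind} show that every $\varphi_z$
is induced by a homeomorphism
$h_z\colon(\Sigma,N)\to(\Sigma',M\sm z)$. In particular $|M|=|N|+1$.

Let the genus be at least two, so that $|M|\geq3$. For $w\neq z$ the
map $p_{\{w\}}\circ\varphi$ has the same kernel as $p_{\{x\}}$, where
$x=h_z^{-1}(w)$. Thus $x$ depends only on $w$. The resulting map
$M\to N$ is injective on each $M\sm z$, and hence on $M$. This is
impossible.

Let the genus be zero, so that $|M|\geq6$. Put $c(z,w)=h_z^{-1}(w)$.
The kernel of $p_{M\sm\{z,w\}}\circ\varphi$ is $F_{c(z,w)}$, so
$c(z,w)=c(w,z)$. Therefore $c$ is a colouring of the edges of the
complete graph on $M$ in which each colour occurs exactly once at each
vertex. Fix two colours $i,j\in N$. The edges of these colours form
disjoint cycles of even length at least four, which cover $M$. Let
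$A_z$ be the pair of neighbours of $z$ in its cycle.

Take an arc $\sigma$ from $i$ to $j$. Then $\varphi_z(T_\sigma)$ is a
left or right twist about a curve that cuts off the pair $A_z$. If $z$
and $w$ are distinct and are not neighbours, the image of
$\varphi(T_\sigma)$ in $\Gamma_{M\sm\{z,w\}}$ is a non-trivial twist
about a curve that cuts off both $A_z$ and $A_w$. Hence
\begin{equation}\label{e-pairs}
A_z=A_w\qquad\text{or}\qquad A_z\sqcup A_w=M\sm\{z,w\}.
\end{equation}
Take $z,z'$ at distance two in a cycle. They have a common neighbour,
so $A_z=A_{z'}$ and the cycle has length four. Now take $w$ in another
cycle. Then $A_w\neq A_z$, and $z'$ belongs to neither set. This
contradicts \eqref{e-pairs}.

\smallskip
\emph{Step 4. Comparison of ranks.}
By Steps 2 and 3 we can fix $z$ with $N=Q_z\sqcup\{y\}$. The subgroup
$H=\varphi(F_y)$ of $F_z$ is finitely generated, non-abelian and
normalised by the image of $\varphi$. By Step 1 the image of
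$\varphi_z$ contains a pseudo-Anosov class. By Lemma \ref{l-index},
$H$ has finite index in $F_z$.

Call an element of $F_y$ or $F_z$ peripheral if it is conjugate to a
power of a loop around a puncture. If $t\in F_y$ is peripheral, its
conjugacy class in $F_y$ is fixed by $\Gamma_N$. So the conjugacy class
of $\varphi(t)$ in $F_z$ is fixed by a pseudo-Anosov class, and
$\varphi(t)$ is peripheral too. We claim that
\begin{equation}\label{e-rank}
\Sigma\text{ and }\Sigma'\text{ have the same genus},\qquad |N|\leq|M|.
\end{equation}
This is clear if $\varphi_z$ is geometric, so let $|Q_z|=s(\Sigma)$.

If $\Sigma$ is the sphere, then $F_y$, and hence $H$, is generated by
peripheral elements. Since $H$ has finite index, peripheral elements
span $H_1(S_z,\Q)$. Thus $\Sigma'$ is a sphere, and $|N|=5\leq|M|$.

Suppose that $\Sigma$ has genus $g\geq2$, and write $N=\{x,y\}$. Let
$t\in F_y$ be the loop around $x$. Its normal closure is $F_x\cap F_y$,
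which contains $[F_x,F_y]$. Two large subgroups do not commute, so
$\varphi(t)\neq1$. On the other hand $t$ is a product of commutators in
$F_y$. Hence $F_z$ has a non-trivial peripheral element that vanishes
in homology, and so $S_z$ has exactly one puncture. Thus $M=\{z,w\}$,
and the genus $g'$ of $\Sigma'$ is at least two because
$|M|>s(\Sigma')$.

By \eqref{e-ind} the set $Q_w$ is a single point. It is not $x$,
because otherwise $H$ would lie in $F_z\cap F_w$, which has infinite
index in $F_z$. So $Q_w=\{y\}$, and $\varphi(F_x)$ has finite index in
$F_w$ by the argument used for $H$. It follows that $\varphi$ covers a
product map
\[
\alpha\times\beta\colon\pi_1(\Sigma)\times\pi_1(\Sigma)\to
\pi_1(\Sigma')\times\pi_1(\Sigma'),
\]
where $\alpha$ and $\beta$ have images of finite index. In particular
$\alpha^*$ and $\beta^*$ are injective on $H^1(\Sigma',\Q)$. Let
$\Delta,\Delta'$ be the cohomology classes of the diagonals of
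$\Sigma^2,(\Sigma')^2$. Since $\Delta'$ vanishes on $\Gamma_M$, the
class $(\alpha\times\beta)^*\Delta'$ vanishes on $\Conf_2(\Sigma)$, so
it is a multiple of $\Delta$. The components of these two classes in
$H^1(\Sigma,\Q)^{\otimes2}$ are tensors of rank $2g'$ and $2g$
respectively. Hence $g=g'$, and \eqref{e-rank} is proved.

\smallskip
\emph{Step 5. Conclusion.}
By \eqref{e-rank} the rank of $F_y$ is at most the rank $r$ of $F_z$.
Its quotient $H$ is free of rank $1+[F_z:H](r-1)$. Therefore $H=F_z$
and $|N|=|M|$. Free groups of finite rank are Hopfian, so $\varphi$ is
injective on $F_y$. The kernel of $\varphi$ then commutes with the
large subgroup $F_y$ of $\Gamma_N$, and is trivial by Lemma
\ref{l-large}. By Theorem \ref{t-inj}, $\varphi$ is geometric.
\end{proof}

\section{A normal form for the plane}
Let $n,m\geq3$, and let $N=\{1,\dots,n,\infty\}$ and
$M=\{1,\dots,m,\infty\}$ be sets of points on the sphere. The centre
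of $P_n$ is infinite cyclic, the quotient by it is $\Gamma_N$, and
$P_n\simeq\Z\times\Gamma_N$ \cite[Ch.~9]{FM}. We keep the notation
$p_Q$ and the word geometric for the compositions with
$P_n\to\Gamma_N$.

A multicurve $\mathcal C$ on the sphere with marked points $M$,
possibly empty, cuts the sphere into pieces indexed by the vertices
$v$ of a tree. Collapsing the boundary circles of a piece to points, we
get a sphere with a set $M_v$ of at least three marked points. We put
$\Gamma_{M_v}=1$ if $|M_v|=3$. Distinct curves of $\mathcal C$ divide
$M$ in different ways, so the stabiliser $P_m(\mathcal C)$ of
$\mathcal C$ in $P_m$ preserves each curve and each piece.

\begin{lem}\label{l-split}
Restriction to the pieces extends to an isomorphism
\[
P_m(\mathcal C)\simeq\Z^{|\mathcal C|+1}\times\prod_v\Gamma_{M_v}.
\]
\end{lem}

\begin{proof}
The stabiliser of $\mathcal C$ in $\Gamma_M$ is a central extension of
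$\prod_v\Gamma_{M_v}$ by the free abelian group on the twists $T_e$,
$e\in\mathcal C$ \cite[Ch.~3]{FM}. It suffices to find for each $e$ a
homomorphism $\Gamma_M\to\Z$ that is $1$ on $T_e$ and $0$ on the other
twists. The complement of each of the two pieces adjacent to $e$ has
at least two components, discs or marked points, besides the one
bounded by $e$. For each piece choose points of $M$ in two of these
components. Under the forgetful map to these four points $T_e$ becomes
a member of a basis of a free group, and the other twists become
trivial.
\end{proof}

This isomorphism is the usual cabling construction. Each curve bounds
a tube of strands, the factors $\Gamma_{M_v}$ braid the strands and
tubes, and the abelian factor twists the tubes and the whole braid.

\begin{thm}\label{t-normal}
The homomorphisms $P_n\to P_m$ are precisely the compositions
\[
P_n\xrightarrow{\ (\lambda,(\varphi_v))\ }
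\Z^{|\mathcal C|+1}\times\prod_v\Gamma_{M_v}\simeq P_m(\mathcal C)
\subset P_m,
\]
where $\mathcal C$ is a multicurve, $\lambda$ is any homomorphism, and
each $\varphi_v$ is of one of the following kinds.
\begin{enumerate}
\item $\varphi_v(b)=f^{\ell(b)}$, with $f\in\Gamma_{M_v}$ and
$\ell\in\mathrm{Hom}(P_n,\Z)$.
\item $\varphi_v=\theta\circ p_Q$, where $|Q|=4$ and $\theta$ is any
homomorphism from the free group $\Gamma_Q$ of rank two to
$\Gamma_{M_v}$.
\item $\varphi_v$ is geometric.
\end{enumerate}
\end{thm}

Recall that $\mathrm{Hom}(P_n,\Z)$ has a basis given by the linking
numbers of pairs of strands, so that all these data are explicit and
can be chosen freely.

\begin{proof}
Any such data define a homomorphism. Conversely, given $\varphi$, let
$\mathcal C$ be a maximal multicurve preserved by its image. Lemma
\ref{l-split} provides $\lambda$ and the $\varphi_v$. By maximality the
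image of $\varphi_v$ preserves no non-empty multicurve. If this image
is cyclic, we are in case (1). Otherwise it is large, and by Lemma
\ref{l-large} the centre of $P_n$ lies in the kernel of $\varphi_v$.
Theorem \ref{t-main} then gives (2) or (3).
\end{proof}

\begin{cor}\label{c-inj}
Let $n\geq4$. A homomorphism $P_n\to P_m$, written as in Theorem
\ref{t-normal}, is injective if and only if it is non-trivial on the
centre and one of the $\varphi_v$ is geometric with $Q=N$.
\end{cor}

\begin{proof}
If there is such a $\varphi_v$, the kernel is central. Since $P_m$ is
torsion-free, the kernel is then trivial or the whole centre. If there
is none, then $\lambda$ and all the $\varphi_v$ have non-trivial
kernels on the factor $\Gamma_N$ of $P_n$. By Lemma \ref{l-large} two
non-trivial normal subgroups of $\Gamma_N$ do not commute, so they
intersect non-trivially. Hence the finitely many kernels have a
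non-trivial intersection.
\end{proof}

\begin{cor}\label{c-fin}
Let $m\geq4$. If the image of a homomorphism $P_n\to P_m$ has finite
index, then $n\geq m$ and the induced map $P_n\to\Gamma_M$ is
geometric.
\end{cor}

\begin{proof}
A subgroup of finite index in $\Gamma_M$ is irreducible, so
$\mathcal C$ is empty. It spans $H_1(\Gamma_M,\Q)$, which has dimension
$\binom m2-1\geq5$, so it is not generated by two elements.
\end{proof}

The last consequence says that, up to homotopy, the only way to add
any number of labelled points to a configuration of $n\geq4$ points is
to place them in clusters around the given points and around infinity.
The case of one added point is due to Chen \cite{Chen2}.

\begin{cor}\label{c-sec}
Let $m>n\geq4$ and let $\varphi$ be a section of the map $P_m\to P_n$
that forgets the last $m-n$ strands. Then in Theorem \ref{t-normal}
there is a piece $v$ such that each component of its complement
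contains exactly one point of $N$, and $\varphi_v$ is the projection
$P_n\to\Gamma_N$ under the resulting identification.
\end{cor}

\begin{proof}
The group $\Gamma_N$ preserves no curve. So each curve of $\mathcal C$
has a side that contains at most one point of $N$. Orient the
corresponding edge of the tree away from this side, and let $v$ be a
sink. Every component of the complement of this piece contains at most
one point of $N$. Thus we may regard $N$ as a subset of $M_v$, and
$p_N\circ\varphi_v$ is the projection $P_n\to\Gamma_N$. In particular
the kernel of $\varphi_v$ is central. Hence $\varphi_v$ is geometric
with $Q=N$, and $M_v=N$.
\end{proof}

\appendix
\section{Subgroups of mapping class groups}
We use the following standard results on the mapping class group of a
hyperbolic surface of finite type. An infinite irreducible subgroup
contains a pseudo-Anosov class, and each of its infinite normal
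subgroups is irreducible (Ivanov \cite{Ivanov}). The normaliser of the
cyclic group generated by a pseudo-Anosov class is virtually cyclic
(McCarthy, see \cite{Ivanov}). A pseudo-Anosov class has no periodic
conjugacy classes in the fundamental group other than the peripheral
ones \cite[Ch.~14]{FM}. We also need the following rigidity theorem.

\begin{thm}[Bell--Margalit \cite{BM}, Kida--Yamagata \cite{KY}]\label{t-inj}
Let $\Sigma$ be the sphere and $|N|\geq5$, or let $\Sigma$ have genus
at least two and $|N|\geq2$. Then every injective homomorphism
$\Gamma_N\to\Gamma_N$ is induced by a homeomorphism of $(\Sigma,N)$,
which may permute $N$ and reverse the orientation.
\end{thm}

\begin{lem}\label{l-large}
The group $\Gamma_M$ is large. Let $G\subset\Gamma_M$ be large. Then
$G$ contains a pseudo-Anosov class, every non-trivial normal subgroup
of $G$ is large, and the centraliser of $G$ in $\Gamma_M$ is trivial.
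\end{lem}

\begin{proof}
The group $\Gamma_M$ is a non-cyclic infinite normal subgroup of the
full mapping class group, so it is large. Since $\Gamma_M$ is
torsion-free, $G$ and its non-trivial normal subgroups are infinite.
They are therefore irreducible and contain pseudo-Anosov classes. If
such a normal subgroup were cyclic, then $G$ would be virtually cyclic
and torsion-free, hence cyclic. Finally, an element $u\neq1$ commuting
with $G$ would generate a cyclic normal subgroup of the large group
$\langle G,u\rangle$.
\end{proof}

In the next two lemmas $|M|>s(\Sigma')$, $z\in M$, and the surface
$S=\Sigma'\sm(M\sm z)$ carries a complete hyperbolic metric of finite
area. The tree in the first lemma is that of \cite{KLS}.

\begin{lem}\label{l-tree}
Let $G\subset\Gamma_M$ be a subgroup whose image in $\Gamma_{M\sm z}$
is reducible. Then $G$ acts on a simplicial tree in such a way that no
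large subgroup of $G$ fixes a point or preserves a line.
\end{lem}

\begin{proof}
Let $\mathcal C$ be a non-empty invariant multicurve on $S$, realised
by geodesics. The vertices of the tree are the components of the
complement of the preimage of $\mathcal C$ in the universal cover, and
its edges are the lifts of the curves. Fix a lift $\tilde z$ of $z$. An
element $g\in G$ is represented by a homeomorphism $f$ of $S$ fixing
$z$. The lift of $f$ that fixes $\tilde z$ acts on the circle at
infinity and permutes the pairs of end points of the lifted geodesics.
This defines the action.

Suppose that $g$ fixes the vertex given by a component $U$. After
changing the metric by an isotopy of $S$, we may assume that
$\tilde z\in U$. Isotope $f$ in $S$ so that it preserves $\mathcal C$.
The corresponding lift preserves $U$. By a further isotopy, supported
away from $\mathcal C$, we can move the image of $\tilde z$ back to
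$\tilde z$ along a path in $U$. The resulting homeomorphism induces the
same automorphism of $\pi_1(S,z)$ as $f$. So it represents $g$, and it
preserves the multicurve $\mathcal C$ in $S\sm z$.

If an element fixes a point of the tree, its square fixes a vertex.
Hence no pseudo-Anosov class in $G$ fixes a point, and by Lemma
\ref{l-large} no large subgroup does. If a large subgroup preserved a
line, the kernel of its action on the line would be a normal subgroup
that is not large, and so would be trivial. The subgroup would then be
a torsion-free subgroup of the infinite dihedral group, hence cyclic.
\end{proof}

The second lemma is an elementary special case of the phenomenon
studied by Scott and Swarup \cite{SS}.

\begin{lem}\label{l-index}
Let $H\subset F_z$ be a finitely generated non-abelian subgroup,
normalised by an element $g\in\Gamma_M$ whose image in
$\Gamma_{M\sm z}$ is pseudo-Anosov. Then $H$ has finite index in $F_z$.
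\end{lem}

\begin{proof}
The covering of $S$ that corresponds to $H$ has finitely many ends. If
the index is infinite, the covering has infinite area, so one of its
ends is a funnel bounded by a closed geodesic. A homeomorphism
representing $g$ lifts to the covering, and some power of the lift
preserves this end. That power fixes the conjugacy class in $\pi_1(S)$
of the image of the geodesic. This class is not peripheral, which is
impossible for a pseudo-Anosov class.
\end{proof}

\end{document}
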